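\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Sp{{\mathbb S}}
\def\B{{\mathbb B}}
\def\CO{{\mathcal O}}
\def\one{{\mathbf 1}}
\def\im{\mathop{\rm Im}\nolimits}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\<{\langle}
\def\>{\rangle}

\title[Spectrum under a lower Ricci bound]{Absolutely continuous spectrum and low frequency asymptotics under a lower bound on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be the Laplacian of a complete Riemannian manifold of dimension $d \geq 3$ with Euclidean volume growth. Assuming only that
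\begin{equation*}
\Ric \geq - C \< r \>^{-2-\rho} , \qquad \rho > 0 ,
\end{equation*}
we show that the absolutely continuous part of $P$ is unitarily equivalent to the Euclidean Laplacian. When $\Ric \geq 0$, we also compute the spectral measure at low frequency, with an error which is small in total variation. The volume assumption cannot be weakened: in every dimension $d \geq 5$, there are manifolds with $\Ric \geq 0$, with volume growth arbitrarily close to the Euclidean one, and with no absolutely continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The Laplacian $P$ of a non-compact manifold is well understood when the metric is given by a model at infinity. For long range perturbations of the Euclidean metric, Bony and H\"afner \cite{BoHa} have shown by Mourre theory that
\begin{equation} \label{a1}
\big\Vert \<x\>^{-\alpha} (P-z)^{-1} \<x\>^{-\beta} \big\Vert \lesssim 1 \qquad \forall z \in \C \setminus \R , \ \vert z \vert < 1 ,
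\end{equation}
if $\alpha , \beta > 1/2$ and $\alpha + \beta > 2$. Sharp versions, and the low frequency behavior of the spectral measure, can be found in \cite{BoRo,BoBu}. At positive energy, one can treat conic ends by microlocal methods (see {\it e.g.} \cite{Me}) and more general ends by commutator methods, provided that the Hessian of an exhaustion function is controlled pointwise (see {\it e.g.} \cite{Do2,Ku,ItSk}). Much less is known under a lower bound on the Ricci curvature alone. If $\Ric \geq 0$, the spectrum is $[0,+\infty[$. This is due to Donnelly \cite{Do1} for Euclidean volume growth and to Wang \cite{Wa} in general (see also \cite{LuZh}). These results do not see the spectral type and, to our knowledge, it was not known whether such a manifold must have any absolutely continuous spectrum. The question is a real one, since a weak perturbation at infinity can destroy the continuous spectrum: this is how Becker and Yang \cite{BeYa} have recently disproved Simon's $L^2$ conjecture for potentials.

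Let $(M,g)$ be a smooth, connected and complete Riemannian manifold of dimension $d \geq 3$, and let $P = - \Delta_g$. We fix $p \in M$ and set $r = \dist (p, \cdot )$. Our assumption on the curvature is one-sided:
\begin{equation} \tag{H1} \label{h1}
\exists \rho , C > 0 \qquad \Ric \geq - C \< r \>^{-2-\rho} g .
\end{equation}
We also suppose that the volume growth is Euclidean:
\begin{equation} \tag{H2} \label{h2}
\exists c > 0 , \ \forall x \in M , \ \forall R \geq 1 \qquad \vol B(x,R) \geq c R^d .
\end{equation}
The asymptotic volume ratio is $\theta = \liminf_{R \to \infty} \vol B(p,R) / ( \vert \B^d \vert R^d )$, where $\B^d$ is the unit ball of $\R^d$.

In particular, the Laplace--Beltrami operators of \cite{BoHa} satisfy these hypotheses. So does every complete manifold with $\Ric \geq 0$ and $\theta > 0$, by the Bishop--Gromov inequality. Such a manifold may have infinite topological type \cite{Men} or many different tangent cones at infinity \cite{CoNa}, so that no model at infinity is available.

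For $f \in L^2(M)$, we denote by $\mu_f = \mu_f'(\lambda) \, d\lambda + \mu_f^{\rm sing}$ the spectral measure of $\sqrt{P}$ associated to $f$. Thus, for almost all $\lambda > 0$,
\begin{equation} \label{a2}
\im \big\< (P - \lambda^2 - i0)^{-1} f , f \big\> = \frac{\pi}{2 \lambda} \mu_f' (\lambda) .
\end{equation}
We introduce the Euclidean density of states and, for $\kappa > 0$, a probability measure on $]0,+\infty[$:
\begin{equation*}
e_0 (\lambda) = (2\pi)^{-d} \vert \Sp^{d-1} \vert \lambda^{d-1} , \qquad d \varpi_\kappa (\lambda) = \frac{2 \kappa \, d\lambda}{\pi (\lambda^2 + \kappa^2)} .
\end{equation*}

\begin{theorem}\sl \label{th1}
Let $d \geq 3$ and assume \eqref{h1} and \eqref{h2}.

$i)$ The absolutely continuous part of $P$ is unitarily equivalent to $-\Delta$ on $L^2(\R^d)$. In other words, it has infinite multiplicity at almost every positive energy.

$ii)$ For all $f \in C_0^\infty(M) \setminus \{ 0 \}$ with $f \geq 0$, we have
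\begin{equation} \label{b1}
\exp \Big( \int_0^\infty \log \frac{\mu_f'}{e_0} \, d\varpi_\kappa \Big) \gtrsim 1 ,
\end{equation}
uniformly in $0 < \kappa < 1$.

$iii)$ If moreover $\Ric \geq 0$, then, for all $f \in C_0^\infty(M)$,
\begin{equation} \label{b2}
\mu_f^{\rm sing} ( [0,\kappa] ) + \int_0^\kappa \Big\vert \mu_f'(\lambda) - \theta^{-1} \big\vert {\textstyle \int_M f} \big\vert^2 e_0(\lambda) \Big\vert \, d\lambda = o ( \kappa^d ) ,
\end{equation}
as $\kappa \to 0$.
\end{theorem}

\begin{theorem}\sl \label{th2}
Let $d \geq 5$ and let $\varphi$ be any positive function with $\varphi(R) \to 0$ as $R \to +\infty$. There exists a complete metric on $\R^{d-2} \times \Sp^2$ such that
\begin{equation*}
\Ric \geq 0 , \qquad \vol B(p,R) \geq \varphi(R) R^d \quad \text{for } R \text{ large enough} ,
\end{equation*}
and whose Laplacian has no absolutely continuous spectrum.
\end{theorem}

\begin{remark}\sl \label{rem1}
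$i)$ By \eqref{b2}, the imaginary part \eqref{a2} of the resolvent has the same leading term at low frequency as on an exact cone, outside a set of frequencies of density zero at $0$. The asymptotics of $\mu_f([0,\kappa])$ alone follow from a theorem of Li \cite{Li}. The point here is that this mass is absolutely continuous and evenly spread.

$ii)$ When $\Ric \geq 0$, the constant in \eqref{b1} is explicit. If $f \geq 0$ is supported in $\{ r \leq R_0 \}$, the left hand side is at least $\theta e^{-4 \kappa R_0} ( \int f )^2$, for all $\kappa > 0$.

$iii)$ The slowest volume growth is also favorable. If $M$ is non-compact, $\Ric \geq 0$ and $\vol B(p,R) \lesssim R$, then the absolutely continuous spectrum of $P$ is $[0,+\infty[$.

$iv)$ In Theorem \ref{th2}, the spectrum is $[0,+\infty[$ by \cite{Wa} and it is purely singular. Hence the limiting absorption principle fails on every interval, and no estimate like \eqref{a1} holds for all manifolds with $\Ric \geq 0$.

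$v)$ We do not prove the uniform bound \eqref{a1}, nor the absence of singular spectrum, under \eqref{h1} and \eqref{h2}. We do not know whether Theorem \ref{th2} holds for $d = 3,4$.
\end{remark}

The proof of Theorem \ref{th1} uses the analyticity of the far field amplitude with respect to the frequency. This idea goes back to Deift and Killip \cite{DeKi} in dimension one and to Denisov \cite{De1,De2} for potentials in higher dimension. Our observation is that, when the phase is the Riemannian distance, the upper bound needed in this method holds on every complete manifold, while the lower bound at imaginary frequency is a comparison theorem. For Theorem \ref{th2}, we build mirrors with non-negative Ricci curvature, which send almost all the rays issued from the tip of a cone back to it. They are placed very far from each other, like the barriers of Pearson \cite{Pe}. Optical devices also appear, for potentials, in \cite{BeYa}. The warped products with a shrinking factor are inspired by those of Nabonnand \cite{Na}.

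\section{Proof of the results}

Throughout, $n = d-1$. Let $H_\tau$ and $G_\kappa$ be the kernels of $e^{-\tau P}$ and $(P+\kappa^2)^{-1}$, and let $\Gamma_\kappa ( \vert x-y \vert )$ be the kernel of $(-\Delta + \kappa^2)^{-1}$ on $\R^d$. We will use three classical results.

\begin{proposition}\sl \label{p1}
$i)$ {\rm (Cheeger--Yau \cite{ChYa})} If $\Ric \geq - n K g$ with $K \geq 0$, then $H_\tau$ is bounded from below by the heat kernel of the simply connected space of curvature $-K$, taken at the same distance. In particular, \eqref{h1} gives $G_1(x,y) \gtrsim 1$ for $\dist(x,y) = 2$, and $\Ric \geq 0$ gives $G_\kappa \geq \Gamma_\kappa ( \dist )$.

$ii)$ {\rm (Li--Yau \cite{LiYa}, Li \cite{Li})} If $\Ric \geq 0$ and $\theta > 0$, then $H_\tau \lesssim \tau^{-d/2}$ and, for fixed $x,y$, $(4\pi\tau)^{d/2} H_\tau(x,y) \to 1/\theta$ as $\tau \to +\infty$.

$iii)$ {\rm (Colding--Minicozzi \cite{CoMi})} If $\Ric \geq 0$ and $\theta > 0$, then $G_0(x,y) / \Gamma_0(r(x)) \to 1/\theta$ as $x \to \infty$, for fixed $y$.
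\end{proposition}

\subsection{The far field on a complete manifold}

No assumption on the curvature is made in this part. For $f \in L^2(M)$ with compact support, $\kappa = \im k > 0$ and $0 < \varepsilon < 2\kappa$, we set
\begin{equation*}
u_k = (P - k^2)^{-1} f , \qquad A_\varepsilon(k) f = \sqrt{\varepsilon} \, k \, e^{-ikr - \varepsilon r/2} u_k .
\end{equation*}
As $\varepsilon \to 0$, this is a substitute for the far field amplitude. By the spectral theorem,
\begin{equation} \label{c1}
I_f(k) := \im \big( k \< u_k , f \> \big) = \frac{1}{2} \int_0^\infty \Big( \frac{\kappa}{\vert \lambda - k \vert^2} + \frac{\kappa}{\vert \lambda + k \vert^2} \Big) d\mu_f(\lambda) .
\end{equation}
The next bound is of Agmon type. What matters is that its constant is sharp.

\begin{lemma}\sl \label{l1}
If $\supp f \subset \{ r \leq R_0 \}$, then $e^{(\kappa - \varepsilon/2) r} \nabla u_k \in L^2$ and
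\begin{equation*}
\Vert A_\varepsilon(k) f \Vert^2 \leq \Big( 1 - \frac{\varepsilon}{4\kappa} \Big)^{-1} e^{2 \kappa R_0} I_f(k) .
\end{equation*}
\end{lemma}

\begin{proof}
Let $w = \exp \big( (2\kappa - \varepsilon) \min ( (r - R_0)_+ , N ) \big)$. This function is bounded, is equal to $1$ on $\supp f$, and satisfies $\vert \nabla w \vert \leq (2\kappa - \varepsilon) w$. We put $X = \Vert w^{1/2} \nabla u_k \Vert$ and $Y = \vert k \vert \Vert w^{1/2} u_k \Vert$. Take the scalar product of $(P-k^2) u_k = f$ with $w u_k$, multiply by $-\overline{k}$ and take the imaginary part. This gives
\begin{equation*}
\kappa (X^2 + Y^2) - \im \Big( \overline{k} \int \overline{u_k} \, \nabla w \cdot \nabla u_k \Big) = I_f(k) .
\end{equation*}
Therefore
\begin{equation*}
I_f(k) \geq \kappa (X^2+Y^2) - (2\kappa - \varepsilon) XY \geq \varepsilon \Big( 1 - \frac{\varepsilon}{4\kappa} \Big) \max (X,Y)^2 .
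\end{equation*}
The lemma follows by letting $N \to \infty$.
\end{proof}

\begin{proposition}\sl \label{p2}
$i)$ If $\supp f \subset \{ r \leq R_0 \}$, then, for all $\kappa > 0$,
\begin{equation*}
\exp \Big( \int_0^\infty \log \Big( \frac{\pi}{2} \mu_f' \Big) d\varpi_\kappa \Big) \geq e^{-2\kappa R_0} \limsup_{\varepsilon \to 0} \Vert A_\varepsilon(i\kappa) f \Vert^2 .
\end{equation*}

$ii)$ Let $f_1 , \ldots , f_N \in L^2$ have compact support. If the Gram matrix of the $A_\varepsilon(i) f_j$ tends to the identity along a sequence $\varepsilon \to 0$, then the absolutely continuous part of $P$ has multiplicity at least $N$ at almost every positive energy.
\end{proposition}

\begin{proof}
Let $\varepsilon \to 0$ along a sequence and let $v_\varepsilon$ be unit vectors of $L^2(M)$. The function $e^{ikR_0} \< A_\varepsilon(k) f , v_\varepsilon \>$ is holomorphic in $\{ \im k > \varepsilon/2 \}$. This is clear if $v_\varepsilon$ has compact support, and follows in general from Lemma \ref{l1}. By the same lemma and Montel's theorem, a subsequence converges to a holomorphic function $F$ on the upper half plane with
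\begin{equation*}
\vert F(k) \vert^2 \leq I_f(k) .
\end{equation*}
According to \eqref{c1}, $I_f$ is the Poisson integral of the even extension of $\frac{\pi}{2} \mu_f$. Since $\vert F \vert^2$ has a harmonic majorant, $F$ belongs to the Hardy space $H^2$ of the disc after a Cayley transform. By Fatou's theorem, its boundary values satisfy
\begin{equation} \label{c2}
\vert F(\pm \lambda) \vert^2 \leq \frac{\pi}{2} \mu_f'(\lambda) \qquad \text{for almost all } \lambda > 0 .
\end{equation}
Jensen's inequality for $H^2$ functions then yields
\begin{equation*}
\log \vert F(i\kappa) \vert^2 \leq \int_0^\infty \log \Big( \frac{\pi}{2} \mu_f' \Big) d\varpi_\kappa .
\end{equation*}
To get $i)$, we choose a sequence realizing the $\limsup$ and $v_\varepsilon$ proportional to $A_\varepsilon(i\kappa) f$.

For $ii)$, let $R_0$ be such that all the $f_j$ are supported in $\{ r \leq R_0 \}$. Let $F_{j\ell}$ be the function associated to $f = f_j$ and to $v_\varepsilon = A_\varepsilon(i) f_\ell / \Vert A_\varepsilon(i) f_\ell \Vert$, along a common subsequence. Then $\det (F_{j\ell})$ belongs to $H^{2/N}$ and does not vanish at $k = i$. Thus the matrix $(F_{j\ell}(\lambda))$ is invertible for almost all $\lambda$. We apply \eqref{c2} to $f = \sum c_j f_j$, for $c$ in a countable dense subset of $\C^N$. For almost all $\lambda > 0$, we obtain
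\begin{equation*}
\forall c \in \C^N , \ \forall \ell \qquad \Big\vert \sum_j c_j F_{j\ell}(\lambda) \Big\vert^2 \leq \frac{\pi}{2} \sum_{j,j'} c_j \overline{c_{j'}} \, \mu'_{f_j , f_{j'}}(\lambda) .
\end{equation*}
The matrix of spectral densities $( \mu'_{f_j,f_{j'}}(\lambda) )$ is therefore positive definite almost everywhere, which proves $ii)$.
\end{proof}

\subsection{Lower bounds at imaginary frequency}

We now assume \eqref{h1} and \eqref{h2}, with $\rho < 1$ without loss of generality. Since $d \geq 3$, the integral representation
\begin{equation*}
\Gamma_\kappa(t) = C_d \, \kappa^{\frac{d-3}{2}} t^{-\frac{n}{2}} e^{-\kappa t} \int_0^\infty e^{-s} s^{\frac{d-3}{2}} \Big( 1 + \frac{s}{2\kappa t} \Big)^{\frac{d-3}{2}} ds
\end{equation*}
shows that $t^n e^{2\kappa t} \Gamma_\kappa(t)^2$ is non-increasing. The value of $C_d$ gives
\begin{equation} \label{c3}
\lim_{t \to \infty} t^n e^{2\kappa t} \Gamma_\kappa(t)^2 = \frac{\pi}{2} (2\pi)^{-d} \kappa^{d-3} .
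\end{equation}
Moreover, integrating by parts against $\vol B(p,R)$, we find for every $R_1 > 0$
\begin{equation} \label{c4}
\liminf_{\varepsilon \to 0} \, \varepsilon \int_{r \geq R_1} e^{-\varepsilon r} r^{-n} \geq \theta \vert \Sp^{d-1} \vert .
\end{equation}
We combine \eqref{c3}, \eqref{c4} and Proposition \ref{p2} $i)$ with the identity $\int \log \lambda \, d\varpi_\kappa = \log \kappa$. If $\supp f \subset \{ r \leq R_0 \}$ and $c > 0$, this gives
\begin{equation} \label{c5}
u_{i\kappa} \geq c \, \Gamma_\kappa(r) \text{ outside a compact set} \quad \Longrightarrow \quad \exp \Big( \int_0^\infty \log \frac{\mu_f'}{e_0} \, d\varpi_\kappa \Big) \geq c^2 \theta e^{-2\kappa R_0} .
\end{equation}

We next recall the Laplacian comparison. Let $z \in M$, $L = r(z)$ and $t = \dist(z,\cdot)$. Along a minimizing geodesic $\gamma$ issued from $z$, the Riccati inequality $(\Delta t)' + (\Delta t)^2/n \leq - \Ric(\dot\gamma,\dot\gamma)$ implies $( t^2 \Delta t - n t )' \leq - t^2 \Ric(\dot\gamma,\dot\gamma)$. Since $r(\gamma(t)) \geq \vert L - t \vert$, we deduce from \eqref{h1} that
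\begin{equation} \label{c6}
\Delta r \leq \frac{n}{r} + C r^{-1-\rho} , \qquad \Delta t \leq \frac{n}{t} + C \big( 4 + (L-t)_+ \big)^{-1-\rho} ,
\end{equation}
with $C$ independent of $z$. As usual, these inequalities hold across the cut locus in the sense of distributions.

\begin{lemma}\sl \label{l2}
Let $t = \dist(z,\cdot)$ and $t_0 , \kappa , c > 0$. Let $\psi \geq 0$ be a Lipschitz function on $[t_0,+\infty[$ such that $t e^{-\kappa t} \psi(t)$ is non-increasing and $\Delta t \leq n/t + \psi(t)$ in $\{ t > t_0 \}$. If $u \geq 0$ is smooth, $(P+\kappa^2) u \geq 0$ in $\{ t > t_0 \}$ and $u \geq c \, \Gamma_\kappa(t_0)$ on $\{ t = t_0 \}$, then
\begin{equation*}
u \geq c \, \Gamma_\kappa(t) \exp \Big( - n \int_{t_0}^t \psi \Big) \qquad \text{in } \{ t \geq t_0 \} .
\end{equation*}
\end{lemma}

\begin{proof}
The function $q_0 = - \Gamma_\kappa' / \Gamma_\kappa$ satisfies $q_0^2 - q_0' - n q_0/t = \kappa^2$ and, by the monotonicity noted above, $q_0 \geq \kappa + \frac{n}{2t}$. Let $v$ be the claimed lower bound and $q = -v'/v = q_0 + n\psi$. Using $-\psi' \geq (1/t - \kappa) \psi$, we get
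\begin{equation*}
\frac{\Delta v - \kappa^2 v}{v} \geq q^2 - q' - \Big( \frac{n}{t} + \psi \Big) q - \kappa^2 \geq \psi \Big( (2n-1) q_0 - \frac{n(n-1)}{t} - n\kappa \Big) \geq 0 .
\end{equation*}
Since $v \to 0$ at infinity, the maximum principle gives $v \leq u$.
\end{proof}

We apply this lemma to $u = G_1(z,\cdot)$, with $t_0 = 2$ and $\psi(t) = C (4 + (L-t)_+)^{-1-\rho}$. Here $\psi' \leq \psi/2$, and $\int_2^L \psi$ is bounded independently of $L$. Together with Proposition \ref{p1} $i)$, this yields
\begin{equation} \label{c7}
G_1(z,x) \gtrsim L^{-n/2} e^{-\dist(z,x)} \qquad \text{whenever } 2 \leq \dist(z,x) \leq L = r(z) .
\end{equation}
To obtain the infinite multiplicity, we need a weak form of the excess estimate of Abresch and Gromoll \cite{AbGr}, which we prove by their barrier argument.

\begin{lemma}\sl \label{l3}
Let $\ell \geq 2$. The following holds for $R$ large enough. Let $L = r(z) \geq 3R$ and let $x_z$ be the point with $r(x_z) = R$ on a minimizing geodesic from $p$ to $z$. Then
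\begin{equation*}
E := r + \dist(z,\cdot) - L \leq 1 \qquad \text{in } B(x_z,\ell) .
\end{equation*}
\end{lemma}

\begin{proof}
The function $E$ is non-negative, $2$-Lipschitz and vanishes at $x_z$. For $R$ large, \eqref{c6} gives $\Delta E \lesssim 1/R$ in $B(x_z,2\ell+1)$. Suppose that $E(y) > 1$ for some $y \in B(x_z,\ell)$, and set $s = \dist(y,\cdot)$. Then $E \geq 1/2$ in $\{ s \leq 1/4 \}$, and $\Delta s \leq C$ in $\{ s > 1/4 \}$ by \eqref{c6}. With $\sigma = C+1$, the function $\beta = e^{-\sigma s} - e^{-\sigma(\ell+1)}$ satisfies $\Delta \beta \geq e^{-\sigma(\ell+1)}$ in $\{ 1/4 < s < \ell+1 \}$. If $R$ is large, $E - \beta/2$ is superharmonic in this set and non-negative on its boundary. Hence $E(x_z) \geq \beta(x_z)/2 > 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We begin with $i)$. Let $\ell \geq 2$ be an integer and let $R$ be as in Lemma \ref{l3}. The constants below do not depend on $\ell$ and $R$. Up to a null set, we split the shell $\{ \vert r - R \vert \leq \ell \}$ into finitely many disjoint Borel sets $\Omega_j$ of positive volume and of diameter at most $1$. We put
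\begin{equation*}
f_j = ( \vol \Omega_j )^{-1/2} e^{-r} \one_{\Omega_j} ,
\end{equation*}
and we denote by $Q_\varepsilon$ the Gram matrix of the $A_\varepsilon(i) f_j$, for $\varepsilon \leq 1$.

Let $f = \sum c_j f_j$. We cut $f$ along the $\CO(\ell)$ shells $\{ m \leq r < m+1 \}$, $m \in \N$, and apply Lemma \ref{l1} to each piece with $R_0 = m+1$. As $I_f(i) \leq \Vert f \Vert^2$ for every $f$, this gives $\Vert A_\varepsilon(i) f \Vert^2 \lesssim \ell \sum \vert c_j \vert^2$. Thus $\Vert Q_\varepsilon \Vert \lesssim \ell$.

On the other hand, let $L = r(z) \geq 3R$. By \eqref{c7} and Lemma \ref{l3}, we have $G_1(z,x) \gtrsim L^{-n/2} e^{-L} e^{r(x)}$ for $x \in B(x_z,\ell)$. The $\Omega_j$ contained in this ball cover $B(x_z,\ell-1)$ up to a null set. Using \eqref{h2}, we obtain
\begin{equation*}
\sum_j \big( (P+1)^{-1} f_j \big)(z)^2 \gtrsim L^{-n} e^{-2L} \vol B(x_z,\ell-1) \gtrsim \ell^d L^{-n} e^{-2L} .
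\end{equation*}
Integrating in $z$ and using \eqref{c4}, we find $\liminf_{\varepsilon \to 0} \operatorname{tr} Q_\varepsilon \gtrsim \ell^d$. A limit point of $Q_\varepsilon$ therefore has rank $N \gtrsim \ell^{d-1}$, and Proposition \ref{p2} $ii)$ applies to $N$ linear combinations of the $f_j$. Since $\ell$ is arbitrary and $P \geq 0$, part $i)$ follows.

We now prove $ii)$. For $0 < \kappa < 1$, we have $u_{i\kappa} \geq u_i > 0$ and $\Gamma_\kappa(1) \leq \Gamma_0(1)$. Lemma \ref{l2}, with $z = p$, $t_0 = 1$ and $\psi(t) = C t^{-1-\rho}$, shows that $u_{i\kappa} \gtrsim \Gamma_\kappa(r)$ in $\{ r \geq 1 \}$, uniformly in $\kappa$. Then \eqref{b1} follows from \eqref{c5}.

It remains to prove $iii)$. Every function of $C_0^\infty$ is a linear combination of non-negative ones. By polarization, we can thus assume that $f \geq 0$ and $\int f = 1$. We write
\begin{equation*}
\nu := \frac{\theta}{e_0} \mu_f = \phi \, d\lambda + \nu^{\rm sing} .
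\end{equation*}
Proposition \ref{p1} $ii)$ gives $\< e^{-\tau P} f , f \> \sim \theta^{-1} (4\pi\tau)^{-d/2}$. By Karamata's theorem, $\mu_f([0,\lambda]) \sim \theta^{-1} \int_0^\lambda e_0$ as $\lambda \to 0$. Integrating by parts, we get $\nu([0,\lambda]) \sim \lambda$ as $\lambda \to 0$ and $\nu([0,\lambda]) \lesssim \lambda$ for all $\lambda$. Consequently,
\begin{equation} \label{c8}
\int_0^\infty \frac{2\kappa \, d\nu(\lambda)}{\pi(\lambda^2+\kappa^2)} \longrightarrow 1 \qquad \text{as } \kappa \to 0 .
\end{equation}
Let $0 < \delta < 1$ and $u_0 = \int G_0(\cdot,y) f(y)$. By Proposition \ref{p1} $iii)$ and Fatou's lemma, there is $R_1$ such that $u_0 > (1-\delta) \theta^{-1} \Gamma_0(R_1)$ on $\{ r = R_1 \}$. As $\kappa \to 0$, $u_{i\kappa}$ increases to $u_0$, uniformly on this compact set by Dini's theorem. For $\kappa$ small, Lemma \ref{l2} with $\psi = 0$ then gives $u_{i\kappa} \geq (1-\delta) \theta^{-1} \Gamma_\kappa(r)$ in $\{ r \geq R_1 \}$. Since $\delta$ is arbitrary, \eqref{c5} implies
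\begin{equation*}
\liminf_{\kappa \to 0} \int_0^\infty \log \phi \, d\varpi_\kappa \geq 0 .
\end{equation*}
Subtracting this from \eqref{c8}, we obtain
\begin{equation*}
\limsup_{\kappa \to 0} \Big( \int_0^\infty ( \phi - 1 - \log \phi ) \, d\varpi_\kappa + \int_0^\infty \frac{2\kappa \, d\nu^{\rm sing}(\lambda)}{\pi(\lambda^2+\kappa^2)} \Big) \leq 0 .
\end{equation*}
Both terms are non-negative, and $\vert \phi - 1 \vert \leq \delta + C_\delta (\phi - 1 - \log \phi)$ for all $\delta > 0$. Restricting the integrals to $[0,\kappa]$, we conclude that $\nu^{\rm sing}([0,\kappa]) + \int_0^\kappa \vert \phi - 1 \vert = o(\kappa)$. As $e_0 \lesssim \kappa^{d-1}$ on $[0,\kappa]$, this proves \eqref{b2}.
\end{proof}

\subsection{Mirrors with non-negative Ricci curvature}

We turn to Theorem \ref{th2}. From now on, $m = d-3 \geq 2$, $M = \R^{m+1} \times \Sp^2$ and $X = \Sp^m \times \Sp^2$. We denote by $s$ the radial variable of $\R^{m+1}$, by $\vartheta$ the polar angle on $\Sp^2$, and by $X^\circ$ the set $\{ 0 < \vartheta < \pi \}$. Let $\iota : X \to X$ be the antipodal map of the factor $\Sp^2$.

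The eigenvalues of the Ricci tensor of $ds^2 + a(s)^2 g_{\Sp^m} + b(s)^2 g_{\Sp^2}$ are
\begin{equation*}
- m \frac{a''}{a} - 2 \frac{b''}{b} , \qquad - \frac{a''}{a} + (m-1) \frac{1 - a'^2}{a^2} - 2 \frac{a'b'}{ab} , \qquad - \frac{b''}{b} + \frac{1 - b'^2}{b^2} - m \frac{a'b'}{ab} .
\end{equation*}
We will use two kinds of pieces.

(I) The functions $a,b$ are proportional and concave, and $0 < a' , b' \leq 1/d$. Then $\Ric \geq 0$.

(II) The function $a$ is a multiple of $\sqrt{s}$, we have $a , b \leq s/d$, and $q = s b'/b$ satisfies $- \frac{1}{10} \leq q \leq \frac{1}{2}$ and $\vert s q' \vert \leq \frac{1}{10}$. Then $s^2 b''/b = sq' + q^2 - q \leq 0.21$. After multiplication by $s^2$, the three eigenvalues are respectively at least $\frac{m}{4} - 0.42$, $d^2 - \frac{1}{2}$ and $d^2 - \frac{m}{4} - 1$. Thus $\Ric > 0$. Note that the condition $a,b \leq s/d$ propagates as $s$ increases.

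We call \emph{thin cone} a metric $ds^2 + s^2 g_X$ with $g_X = \alpha^2 g_{\Sp^m} + \beta^2 g_{\Sp^2}$ and $0 < \alpha , \beta \leq 1/d$. Any piece (II) can be \emph{continued to a thin cone}. Indeed, we first bring $q$ slowly to $1/2$, so that $a$ and $b$ become proportional. We then make them affine by a piece (I), and we translate $s$.

A metric on $M$ is called \emph{admissible} if $\Ric \geq 0$ and if it is a thin cone outside a compact set, up to a translation of $s$. It is then complete, with $\theta > 0$. Such metrics exist. For $s \leq d^2$, take $b = 1$ and $a$ concave, equal to $s$ near $0$ and to $\sqrt{s}$ for $s \geq 2$. This is a product of two metrics of non-negative curvature, which is of type (II) at $s = d^2$ and can be continued to a thin cone.

\begin{lemma}\sl \label{l4}
Fix a thin cone. There exist metrics $g_j$, $j \in \N$, on $Y = \, ]0,+\infty[ \times X$ with $\Ric \geq 0$, equal to this cone for $s \leq 2$ and to a translated thin cone for $s$ large, with the following properties. Let $\gamma_\omega$ be the geodesic of $g_j$ such that $\gamma_\omega(t) = (t,\omega)$ for $0 < t \leq 2$. There are connected open sets $B_j \subset X$, smooth involutions $\iota_j$ of $X$ preserving $B_j$, and numbers $4 \leq T_j' \leq T_j - 2$ with $T_j / T_j'$ bounded, such that:

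$i)$ For all $\omega \in X$, we have $\gamma_\omega(t) \in \{ s > 2 \}$ for $2 < t \leq T_j'$.

$ii)$ For all $\omega \in B_j$, we have $\gamma_\omega(t) \in \{ s > 2 \}$ for $2 < t < T_j - 2$, and $\gamma_\omega(T_j - t) = (t , \iota_j \omega)$ for $0 < t \leq 2$.

$iii)$ $\iota_j \to \iota$ in $C^1$, and each compact subset of $X^\circ$ is contained in $B_j$ for $j$ large.
\end{lemma}

\begin{proof}
We first define a warped product $g_*$ on $Y$. Let $\phi$ be concave, equal to $s$ for $s \leq 2$ and to $\sqrt{3s}$ for $s \geq 4$. We take $a = \alpha \phi$ everywhere and $b = \beta \phi$ for $s \leq 7$. For $s \geq 7$, we use a piece (II) in which $q$ decreases to $-1/10$ and then remains constant. Thus $\Ric \geq 0$, $\Ric > 0$ for $s \geq 4$, and $b$ is a multiple of $s^{-1/10}$ for $s$ large.

We next deflect the radial geodesics. Let $\delta = 1/(j+2)$ and let $w \in C^\infty(\Sp^2)$ be a function of $\vartheta$ with $\vert w' \vert \leq 1$ and $w = \vartheta$ on $[\delta,\pi-\delta]$. For $\eta > 0$ small, let $\Psi_\eta$ be the solution close to $s$ of
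\begin{equation*}
\vert d\Psi_\eta \vert_{g_*} = 1 \quad \text{for } 4 \leq s \leq 7 , \qquad \Psi_\eta = 6 + \eta w \quad \text{for } s = 6 .
\end{equation*}
By the method of characteristics, $\Psi_\eta \to s$ in $C^\infty$ as $\eta \to 0$. Let $\chi(s)$ vanish near $]0,5]$ and be equal to $1$ near $[6,+\infty[$, and put $\Psi = s + \chi(s) (\Psi_\eta - s)$. In $\{ 5 \leq s \leq 6 \}$, we replace $g_*$ by $\vert d\Psi \vert_{g_*}^2 \, g_*$. The new metric is smooth, and still satisfies $\Ric \geq 0$ if $\eta$ is small. For this metric, $\vert d\Psi \vert = 1$ in $\{ s \leq 6 \}$, so the $\gamma_\omega$ are the gradient lines of $\Psi$ in that region. Hence $\gamma_\omega$ reaches $\{ s = 6 \}$ at a point $(6,\Phi(\omega))$, at the time $6 + \eta w(\Phi(\omega))$, and with tangential momentum $\eta \, dw$. Here $\Phi$ is a diffeomorphism of $X$ which acts only on $\Sp^2$ and tends to the identity in $C^1$ as $\eta \to 0$. We set
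\begin{equation*}
B_j = \Phi^{-1} ( \{ \delta < \vartheta < \pi - \delta \} ) , \qquad \iota_j = \Phi^{-1} \circ \iota \circ \Phi .
\end{equation*}

In $\{ s \geq 6 \}$, the projection of $\gamma_\omega$ on $\Sp^2$ follows a great circle with constant angular momentum $J = \eta \vert w' \vert \leq \eta$, and $\dot{s}^2 = 1 - J^2/b^2$. Let $s_\eta > 6$ be the solution of $b(s_\eta) = \eta$, which tends to infinity as $\eta \to 0$. No geodesic $\gamma_\omega$ turns back before reaching $s_\eta$, so that $i)$ holds with $T_j' = s_\eta/2$. If $\omega \in B_j$, then $J = \eta$. The geodesic turns back at $s_\eta$ and returns to $\{ s = 6 \}$ after a time $T(\eta)$, having travelled through an angle $\Theta(\eta)$ along a meridian great circle, where
\begin{equation*}
T(\eta) = 2 \int_6^{s_\eta} \frac{ds}{\sqrt{1 - \eta^2/b^2}} , \qquad \Theta(\eta) = 2 \int_6^{s_\eta} \frac{\eta \, ds}{b^2 \sqrt{1 - \eta^2/b^2}} .
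\end{equation*}
Since $b$ is a multiple of $s^{-1/10}$ at infinity, $2(s_\eta - 6) \leq T(\eta) \lesssim s_\eta$. Moreover, $\Theta$ is continuous and $\Theta(\eta) \gtrsim s_\eta/\eta \to +\infty$. We can therefore choose $\eta$ as small as we like with $\Theta(\eta) \in \pi + 2\pi\Z$. We take it so small that $iii)$ holds.

For $\omega \in B_j$, the geodesic then comes back at the point $(6,\iota\Phi(\omega))$. Having turned by $\pi$ modulo $2\pi$, it has tangential momentum $-\eta \, d\vartheta$, so its momentum is exactly $-d\Psi$. It thus runs backwards along $\gamma_{\iota_j \omega}$. Since $\vartheta \circ \iota = \pi - \vartheta$, the total length is $T_j = 12 + \eta\pi + T(\eta)$, which does not depend on $\omega$. This proves $ii)$. Finally, we continue the metric to a thin cone in $\{ s \geq s_\eta + 1 \}$, which does not affect $i)$ and $ii)$.
\end{proof}

\subsection{Absence of absolutely continuous spectrum}

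Let $g$ be admissible, $f \in C_0^\infty(M)$ and $k > 0$. We recall the scattering theory on conic ends from \cite{Me}. For all $\phi_- \in C^\infty(X)$, there is a unique solution of $(P-k^2) u = f$ of the form
\begin{equation} \label{d1}
u = s^{-n/2} \big( e^{iks} ( \phi_+ + \CO(s^{-1}) ) + e^{-iks} ( \phi_- + \CO(s^{-1}) ) \big) ,
\end{equation}
with amplitudes which are smooth in $(1/s,\omega)$ up to $1/s = 0$. We have $\phi_+ = {\mathcal F} f + S \phi_-$, where the scattering matrix $S$ is unitary on $L^2(X)$, and ${\mathcal F}$ is bounded from the $L^2$ functions supported in a fixed compact set to $L^2(X)$. Let $\T$ be the unit circle.

\begin{lemma}\sl \label{l5}
Let $\delta > 0$. For almost all $z \in \T$, there exists $\phi_- \in C_0^\infty(X^\circ)$ such that
\begin{equation} \label{d2}
\Vert \phi_+ - \overline{z} \, \iota^* \phi_- \Vert \big( \Vert \phi_+ \Vert + \Vert \phi_- \Vert \big) < \delta .
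\end{equation}
\end{lemma}

\begin{proof}
The products of spherical harmonics form an orthonormal basis of $L^2(X)$ made of eigenfunctions of $\iota^*$ and of $-\Delta_X$. Let $\phi$ be one of them, with $-\Delta_X \phi = ( \nu^2 - (d-2)^2/4 ) \phi$ and $\nu > 0$. The function $u^0 = \sqrt{2\pi k} \, s^{1-d/2} J_\nu(ks) \phi$ solves the homogeneous equation on the cone, with $\phi_\pm = e^{\mp i (\nu\pi/2 + \pi/4)} \phi$. Let $\chi(s)$ be supported in the conic region and equal to $1$ near infinity. Applying the above to $\chi u^0$ and using $\vert J_\nu(x) \vert \leq (x/2)^\nu / \Gamma(\nu+1)$, together with $2 J_\nu' = J_{\nu-1} - J_{\nu+1}$, we get
\begin{equation*}
\Vert S \phi + i e^{-i\pi\nu} \phi \Vert = \big\Vert {\mathcal F} [P,\chi] u^0 \big\Vert = \CO ( \nu^{-\infty} ) .
\end{equation*}
Thus $W = \iota^* S$ is a trace class perturbation of a diagonal unitary operator. The absolutely continuous parts of two unitary operators with trace class difference are unitarily equivalent \cite{BiKr}, so $W$ has purely singular spectrum.

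For $0 < \tau < 1$, let $\phi_- = (\tau \overline{z} - W)^{-1} \iota^* {\mathcal F} f$. Then $\phi_+ = \tau \overline{z} \, \iota^* \phi_-$, and the left hand side of \eqref{d2} is at most $2 (1-\tau^2) \Vert \phi_- \Vert^2$. This is twice the Poisson integral of a spectral measure of $W$ at the point $\tau \overline{z}$. As this measure is singular, the integral tends to $0$ as $\tau \to 1$ for almost all $z$. We conclude by the density of $C_0^\infty(X^\circ)$ in $L^2(X)$.
\end{proof}

To follow the waves through the mirror, we use Maslov's canonical operator (see \cite{MaFe} or \cite[Section 1]{Du}), in the following form. Let $\Lambda \subset \{ \vert \xi \vert = 1 \} \subset T^*Y$ be a simply connected, injectively immersed Lagrangian submanifold. Let $t$ be a primitive of $\xi \cdot dx$ on $\Lambda$, and let ${\mathfrak m}$ be a smooth positive density on $\Lambda$, invariant under the geodesic flow. There exist linear maps $K_h : C_0^\infty(\Lambda) \to C_0^\infty(Y)$ such that, for each $\sigma$ and as $h \to 0$:

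(K1) $\int_Y \chi \vert K_h \sigma \vert^2 \to \int_\Lambda \chi \vert \sigma \vert^2 d{\mathfrak m}$ for every bounded continuous function $\chi$ on $Y$.

(K2) $( - h^2 \Delta_Y - 1 ) K_h \sigma = - 2ih K_h \dot\sigma + \CO_{L^2}(h^2)$, where $\dot\sigma$ is the derivative along the unit speed geodesic flow.

(K3) Suppose that the projection $\Lambda \to Y$ is a local diffeomorphism at all the points of $\supp \sigma$ lying above some open set. Then, locally in this set, $K_h \sigma$ is the sum over these points of $\zeta e^{it/h} \vert d{\mathfrak m} / d\vol \vert^{1/2} \sigma$, up to an error which is $\CO(h)$ together with its $h\nabla$ derivative. The Maslov factor $\zeta \in \{ \pm 1 , \pm i \}$ is locally constant and does not depend on $\sigma$ and $h$.

For any complete metric $g$ on $M$, we now define
\begin{equation*}
D_g(f,k) = \inf_{u \in C_0^\infty(M)} \, ( 1 + \Vert u \Vert ) \, \big\Vert (P-k^2) u - f \big\Vert .
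\end{equation*}

\begin{proposition}\sl \label{p3}
Let $g$ be admissible, $f \in C_0^\infty(M)$, $I \subset \, ]0,+\infty[$ a compact interval and $\delta > 0$. There exists $\theta' > 0$ with the following property. For every compact set $K$, there is an admissible metric $g'$, equal to $g$ on $K$ and with asymptotic volume ratio $\theta'$, such that
\begin{equation*}
\big\vert \{ k \in I ; \ D_{g'}(f,k) \geq \delta \} \big\vert < \delta .
\end{equation*}
\end{proposition}

\begin{proof}
We apply Lemma \ref{l4} to the end of $g$. For $R$ large, let $g_{j,R}$ be equal to $g$ for $s \leq 2R$, and to the pull-back of $R^2 g_j$ by $(s,\omega) \mapsto (s/R,\omega)$ for $s \geq R$. This metric is admissible, and its asymptotic volume ratio does not depend on $R$. We first fix $k$ and $j$ and construct approximate solutions.

Let $\Lambda$ be the set of the unit covectors of the $\gamma_\omega$, with $(t,\omega)$ in the union of $]0,T_j'[ \times X$ and $]0,T_j[ \times B_j$. This Lagrangian is injectively immersed, since $(t,\omega)$ is recovered by following the flow backwards to the tip of the cone. It retracts onto $X$ and is therefore simply connected. On $\Lambda$, we have $\xi \cdot dx = dt$, and we take $d{\mathfrak m} = dt \, d\omega$. Above $\{ s < 2 \}$, it consists of the two sheets $t = s$ and $t = T_j - s$. We normalize the Maslov factor to be $1$ on the first one. On the second one, which is connected, it is a constant $\zeta_j$. We set
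\begin{equation*}
h = \frac{1}{kR} , \qquad z = z(R) = \zeta_j e^{ikRT_j} , \qquad U_j \phi = \vert \det d\iota_j \vert^{1/2} \phi \circ \iota_j .
\end{equation*}
The operator $U_j$ is a unitary involution of $L^2(X)$, and $U_j \to \iota^*$ strongly.

Let $\phi_- \in C_0^\infty(B_j)$ and let $u^{\rm in}$ be the corresponding solution \eqref{d1} for the metric $g$. Let $\chi_0 \in C_0^\infty(]0,T_j[ ; [0,1])$ be equal to $1$ on $[\frac{1}{2} , T_j - \frac{1}{2}]$. Let $\chi_1 \in C^\infty(\R ; [0,1])$ be a fixed function, equal to $1$ on $]-\infty,\frac{1}{2}]$ and to $0$ near $[1,+\infty[$. We define
\begin{equation*}
\sigma(t,\omega) = \chi_0(t) \Big( \overline{z} U_j \phi_- + \chi_1 (t/T_j') \big( \phi_+ - \overline{z} U_j \phi_- \big) \Big)(\omega) , \qquad u^{\rm out}(s,\omega) = R^{-n/2} (K_h \sigma)(s/R,\omega) .
\end{equation*}
Then $\sigma \in C_0^\infty(\Lambda)$. As $\sigma$ is affine in $\overline{z}$, (K1)--(K3) hold uniformly in $z$. By (K3) and the choice of $z$, the functions $u^{\rm in}$ and $u^{\rm out}$ have the same leading term in $\{ \frac{3}{2} R \leq s \leq \frac{7}{4} R \}$. Their difference and its gradient are thus $\CO(R^{-n/2-1})$ in this region. We glue them by setting
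\begin{equation*}
u = \chi(s/R) u^{\rm in} + ( 1 - \chi(s/R) ) u^{\rm out} \in C_0^\infty(M) ,
\end{equation*}
where $\chi = 1$ for $s \leq 3/2$ and $\chi = 0$ for $s \geq 7/4$.

Let $P'$ be the Laplacian of $g_{j,R}$. The commutator with $\chi(s/R)$ contributes $\CO(R^{-3/2})$ to $\Vert (P'-k^2) u - f \Vert$. The rest is estimated by (K1) and (K2), noting that $\chi_0'$ vanishes above $\{ s > 1/2 \}$. Since the rescaling multiplies the norms by $R^{1/2}$ and $T_j \lesssim T_j'$, we obtain, as $R \to \infty$,
\begin{align*}
\Vert u \Vert &\leq C R^{1/2} \big( T_j^{1/2} ( \Vert \phi_+ \Vert + \Vert \phi_- \Vert ) + o(1) \big) , \\
\big\Vert (P'-k^2) u - f \big\Vert &\leq C k R^{-1/2} \big( T_j^{-1/2} \Vert \phi_+ - \overline{z} U_j \phi_- \Vert + o(1) \big) ,
\end{align*}
with $C$ independent of $j$, $k$ and $\phi_-$. The length $T_j$ cancels in the product:
\begin{equation} \label{d3}
D_{g_{j,R}}(f,k) \leq C^2 k \, \Vert \phi_+ - \overline{z(R)} U_j \phi_- \Vert \big( \Vert \phi_+ \Vert + \Vert \phi_- \Vert \big) + o(1) .
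\end{equation}

We now average in $R$. For $L \in \N$ large, let
\begin{equation*}
N_j(k,L) = L^{-1} \big\vert \{ R \in [L,2L] ; \ D_{g_{j,R}}(f,k) \geq \delta \} \big\vert .
\end{equation*}
Note that $D_{g_{j,R}}(f,k)$ is upper semicontinuous in $(k,R)$, hence measurable. Fix $k$ and $\varepsilon > 0$. We apply Lemma \ref{l5} with $\delta/(2C^2k)$ in place of $\delta$. Since \eqref{d2} is an open condition in $z$, finitely many functions $\phi_-$ suffice for all $z$ in a compact set $Z \subset \T$ of normalized measure at least $1-\varepsilon$. For $j$ large, they are supported in $B_j$, and \eqref{d2} still holds on $Z$ with $U_j$ instead of $\iota^*$. By \eqref{d3}, we then have $D_{g_{j,R}}(f,k) < \delta$ as soon as $R$ is large and $z(R) \in Z$. As $z(R)$ turns around $\T$ at constant speed, $\limsup_L N_j(k,L) \leq \varepsilon$. We have proved that
\begin{equation*}
\forall k > 0 \qquad \lim_{j \to \infty} \limsup_{L \to \infty} N_j(k,L) = 0 .
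\end{equation*}
Since $0 \leq N_j \leq 1$, Fatou's lemma and dominated convergence provide a $j$ such that $\int_I N_j(k,L) \, dk < \delta$ for all large $L$. By Fubini's theorem, $g' = g_{j,R}$ has the required property for some $R \in [L,2L]$, and $L$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let ${\mathcal D} \subset C_0^\infty(M)$ be a countable set which is dense in $C_0^\infty(M)$, and hence in $L^2$ for every metric. Let $(f_\ell,N_\ell)_{\ell \geq 1}$ be an enumeration of the pairs $(f,N)$ with $f \in {\mathcal D}$ and $N \geq 2$ an integer. Starting from an admissible metric $g^0$, we obtain $g^\ell$ from $g^{\ell-1}$ by Proposition \ref{p3}, with $f = f_\ell$, $I = [1/N_\ell,N_\ell]$, $\delta = 1/N_\ell$, and $K$ the closed ball of center $p$ and radius $R_\ell$ for $g^{\ell-1}$. Let $\theta_\ell$ be the asymptotic volume ratio of $g^\ell$. It is known before $R_\ell$ is chosen.

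The set $\{ k \in I ; \ D_{g^\ell}(f_\ell,k) < 1/N_\ell \}$ is a union of open subsets of $I$, indexed by $u \in C_0^\infty(M)$. Finitely many of them already cover $I$ up to a set of measure less than $1/N_\ell$. Hence the conclusion of Proposition \ref{p3} remains true for every metric which agrees with $g^\ell$ on some compact set $K_\ell$. We can assume that the $K_\ell$ exhaust $M$. We choose $R_\ell \geq R_{\ell-1} + 1$ so large that the ball contains $K_1 , \ldots , K_{\ell-1}$ and that $\varphi \leq \theta_\ell \vert \B^d \vert$ on $[R_\ell,+\infty[$.

The metrics $g^\ell$ are eventually constant on each compact set. Their limit $g$ has the same balls $B(p,R)$ as $g^\ell$ for $R \leq R_{\ell+1}$. It is thus complete, with $\Ric \geq 0$. For $R_\ell \leq R \leq R_{\ell+1}$, the Bishop--Gromov inequality for $g^\ell$ gives
\begin{equation*}
\vol B(p,R) \geq \theta_\ell \vert \B^d \vert R^d \geq \varphi(R) R^d .
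\end{equation*}
Moreover, for all $f \in {\mathcal D}$ and $N \geq 2$, we have $D_g(f,k) < 1/N$ on $[1/N,N]$ outside a set of measure less than $1/N$. Therefore $D_g(f,k) = 0$ for almost all $k > 0$.

Consider such a $k$ and let $\delta > 0$. Choose $u$ with $(1+\Vert u \Vert) \Vert (P-k^2) u - f \Vert \leq \delta$, and set $\eta = \delta (1+\Vert u \Vert)^{-2} \leq \delta$. The spectral theorem yields
\begin{equation*}
\big\Vert \one_{[k^2-\eta , k^2+\eta]}(P) f \big\Vert^2 \leq \big( \eta \Vert u \Vert + \Vert (P-k^2) u - f \Vert \big)^2 \leq 4 \eta^2 (1+\Vert u \Vert)^2 = 4 \delta \eta .
\end{equation*}
Since $\delta$ is arbitrary, Lebesgue's differentiation theorem shows that $\mu_f' = 0$ almost everywhere. As ${\mathcal D}$ is dense, $P$ has no absolutely continuous spectrum.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem1} $ii)$ and $iii)$]
In the setting of $ii)$, Proposition \ref{p1} $i)$ gives $u_{i\kappa} \geq \Gamma_\kappa(r+R_0) \int f$. By \eqref{c3}, $\Gamma_\kappa(r+R_0)/\Gamma_\kappa(r) \to e^{-\kappa R_0}$ at infinity, and it is enough to apply \eqref{c5}.

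For $iii)$, let $b$ be the Busemann function of a ray issued from $p$, normalized so that $b \leq r$. Then $\vert \nabla b \vert = 1$ almost everywhere, and $\Delta b \geq 0$ since $\Ric \geq 0$. With $\sigma = 1-\varepsilon$ and $0 < \varepsilon < 1$, we thus have $(P+1) e^{\sigma b} \leq 2\varepsilon e^{\sigma r}$ in the sense of distributions. Let $f \in C_0^\infty(M) \setminus \{ 0 \}$ be non-negative. By Lemma \ref{l1}, $e^{\sigma r} ( u_i + \vert \nabla u_i \vert ) \in L^1$, so we can pair this inequality with $u_i \geq 0$. This gives
\begin{equation*}
1 \lesssim \int f e^{\sigma b} \leq 2\varepsilon \int u_i \, e^{\sigma r} \leq 2 \Vert A_\varepsilon(i) f \Vert \Big( \varepsilon \int e^{-\varepsilon r} \Big)^{1/2} \lesssim \Vert A_\varepsilon(i) f \Vert ,
\end{equation*}
where the last step uses the linear volume growth. Proposition \ref{p2} $i)$ then shows that $\mu_f' > 0$ almost everywhere on $]0,+\infty[$.
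\end{proof}

\end{document}
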